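\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cnn}{\C^{n\times n}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\mum}{\mu_{\max}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\linea}{\par\smallskip\hrule\smallskip\noindent}

\title{\bf A deterministic, stable algorithm for the eigenpair problem
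in nearly matrix multiplication time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bf Abstract.} We give a deterministic algorithm that diagonalizes an
arbitrary complex $n\times n$ matrix with backward error $\delta$. It
performs $O(n^{\omega+\eta}\log^c(n/\delta))$ floating-point operations
on numbers with $O(\log(n/\delta))$ bits. Here $\omega$ is the exponent
of matrix multiplication and $\eta>0$ is arbitrary. As a consequence, all
eigenpairs of a Gaussian matrix can be approximated in Smale's sense,
deterministically, at average cost $O(n^{\omega+\eta})$. The constants
are large and we make no claim of practical efficiency.}
\end{quote}

\hfill\begin{minipage}{7.5cm}{\small\em
Give a provable randomized algorithm for backward error diagonalization
or Schur form with runtime $O(n^3\log^c(n/\delta))$ that only uses
$O(\log(n/\delta))$ bits of precision.}

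\hfill{\small Amsel et al.~\cite[Problem~3.3]{Simons}}
\end{minipage}

\section{Introduction}

\subsection{The problem}

Armentano, Beltr\'an, B\"urgisser, Cucker and Shub~\cite{ABBCS} answered
a question of Demmel by giving a stable algorithm for the eigenpair
problem with a proven polynomial cost. It finds all eigenpairs of a
Gaussian matrix at average cost $O(n^9)$, and its smoothed cost is
$O(n^9/\sigma^2)$.

Ideally, such an algorithm would accept every matrix, use no randomness,
cost about as much as a matrix product, and reach backward error $\delta$
with $O(\log(n/\delta))$ bits of precision. The best algorithms we know of
each meet some of these demands.
\begin{itemize}
\item Banks, Garza-Vargas, Kulkarni and Srivastava~\cite{BGKS}
diagonalize with $O(n^{\omega+\eta}\log^2(n/\delta))$ operations. Their
algorithm is randomized and uses $O(\log^4(n/\delta)\log n)$ bits.
\item Colbrook~\cite{ColSchur} computes a Schur form with
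$O(\log(n/\delta))$ bits, which settles the problem quoted above. The
algorithm is randomized and performs $O(n^3\log^2(n/\delta))$ operations.
\item Colbrook~\cite{ColDet} deterministically finds a nearby matrix with
a well-conditioned eigenproblem, together with its eigenpairs, which
settles \cite[Problem~3.1]{Simons}. The algorithm performs
$O(n^3\operatorname{polylog}(n/\delta))$ operations in exact arithmetic.
\end{itemize}
We show that the four demands can be met together.
\medskip

\noindent{\bf Main results.} {\sl For every $\eta>0$ there is a
deterministic algorithm which, for any $A\in\Cnn$ with $\|A\|\le1$,
computes a diagonalization and a Schur form of $A$ with backward error
$\delta$. It uses $O(n^{\omega+\eta}\log^c(n/\delta))$ operations and
$O(\log(n/\delta))$ bits. The eigenvector condition number and the inverse
eigenvalue gap of the output are polynomial in $n/\delta$. Approximations
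\`a la Smale of all the eigenpairs of $A$ itself are obtained at average
cost $O(n^{\omega+\eta})$ and smoothed cost
$O(n^{\omega+\eta}\log^c(2/\sigma))$.}
\medskip

The precise statements are Theorems~\ref{thm:main} and~\ref{thm:smale}.

\subsection{Remarks on approximations}

A \emph{backward} approximation is an exact eigendecomposition
$VDV^{-1}$ of a matrix near $A$. It can be asked for whatever $A$ is. An
approximation \emph{\`a la Smale}, called an approximate eigenpair
in~\cite[Definition~2.11]{ABBCS}, is a point from which Newton's method
converges to an eigenpair of $A$ at a quadratic rate from the first step.
This is a stronger requirement, and it makes sense for simple eigenvalues.
We obtain the second kind from the first by reducing $\delta$ until a
computable certificate holds.

\subsection{Remarks on complexity}

Our bound for backward approximations is a worst-case bound. Probability
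enters only in Theorem~\ref{thm:smale}, to estimate the condition number
of the input. One has $\omega<2.372$ by~\cite{Alman}, and any better bound
on $\omega$ carries over. The exponent $\omega$ is the natural limit, see
Remark~\ref{rem:opt}.

Two things are not improved. The exponent $c$ of the logarithm is absolute
but large, whereas it is $2$ in~\cite{BGKS,ColSchur}. The degree of our
polynomial bound on the conditioning of the output is large and depends on
$\eta$, whereas~\cite{BGKS} has $\|V\|\|V^{-1}\|=O(n^{2.5}/\delta)$
and~\cite{ColDet} has degree $20/3$.

\subsection{Remarks on numerical stability}

We use the standard floating-point model. Arithmetic operations and square
roots have relative error at most $\mathbf u$, comparisons are exact, and
there is no overflow or underflow. The number of bits is
$\log_2(1/\mathbf u)$. Indices and counters are integers of comparable
length. Multiple precision is never simulated.

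By a theorem of Demmel, Dumitriu, Holtz and Kleinberg~\cite{DDHK}, for each
$\eta>0$ two $n\times n$ matrices $X,Y$ can be multiplied with
$\MM(n)=C_\eta n^{\omega+\eta/2}$ operations and error at most
$n^{C_\eta}\mathbf u\|X\|\|Y\|$, provided $\mathbf u\le n^{-C_\eta}$. We fix
such a routine and build all other matrix computations from it.

\subsection{Earlier and related work}

The idea of regularizing a matrix by a small perturbation and then
dividing its spectrum was made rigorous in~\cite{BGKS}, with a Gaussian
perturbation. Our task is to replace that perturbation. The closest
precedent is~\cite{ColDet}, where rank-one perturbations are chosen to
increase the logarithm of the discriminant and progress is certified by
Jensen's formula. We also climb subharmonic potentials, and one of ours is
a regularized logarithmic discriminant. The difference is that our
potentials can be evaluated in low precision without knowing any
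eigenvalue, and that our steps may have large rank, so that a small power of $n$
(times a power of $\log(1/\delta)$) of them suffices.

For Hermitian matrices, Shah~\cite{Shah} gave a randomized algorithm with
logarithmic precision and Sobczyk~\cite{Sob} a deterministic one in exact
arithmetic, both in nearly matrix multiplication time.

Several of our tools are borrowed. Regularized determinants and their
Riesz measures come from the theory of the Brown measure~\cite{Brown,HS}.
Ambainis and Smith~\cite{AS} observed that small-bias sets of Pauli
matrices imitate random unitaries. Section~\ref{sec:lift} uses them to
build a quantitative, adaptive version of a lossy rank condenser,
cf.~\cite{FG}. Small deterministic steps replace a random matrix, in a
different setting, in~\cite{WLZ}. We also use block recursion as
in~\cite{DDH}, cyclic reduction~\cite{BGN}, the geometry of two
projections~\cite{Halmos}, and a decomposition of the logarithmic kernel in
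the manner of~\cite{FdlL}.

\subsection{Plan of the paper}

Section~\ref{sec:main} introduces the tools, describes the algorithms and
deduces the main theorems from four propositions. Each of the remaining
sections proves one of these propositions.

\section{Preliminaries, main ideas, and main results}\label{sec:main}

\subsection{Parameters and conventions}

We write $\|\cdot\|$ for the spectral norm, $\|\cdot\|_F$ for the Frobenius
norm, $D(c,t)$ for a closed disc, and $A-z$ for $A-zI$. The mean over the
circle $|\theta|=1$ is $\mean{\cdot}_\theta$. Always $n\ge2$ and
$0<\delta\le1/2$.

We fix a positive integer $\nu$, to be determined by $\eta$, and work with
an integer $p$ such that
\begin{equation}\label{eq:p}
 p\ge p_0(\nu),\qquad n\le p^\nu,\qquad \log(1/\delta)\le p .
\end{equation}
Constants in $O(\cdot)$ are absolute, and those in $O_\nu(\cdot)$ may depend
on $\nu$ and $\eta$. The threshold $p_0(\nu)$ is large enough for the
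finitely many asymptotic inequalities in $p$ used below.

A quantity is \emph{moderate} if it is at most $(p/\delta)^{O_\nu(1)}$. A
computation is \emph{cheap} if it is deterministic and takes
$p^{O(1)}\MM(n)$ operations with $O_\nu(\log(p/\delta))$ bits. It is
essential that the exponent in $p^{O(1)}$ does not depend on $\nu$. To
\emph{approximate} a quantity is to compute it within any prescribed $\xi$
with $1/\xi$ moderate.

\subsection{Regularized determinants}

For $M\in\Cnn$ and $\e>0$ put
\[
 \Phi_\e(M)=\tfrac12\log\det(M^*M+\e^2),\qquad
 P_\e(M)=\e^2(M^*M+\e^2)^{-1},\qquad r_\e(M)=\tr P_\e(M).
\]
Let $N_\e(M)$ be the number of singular values of $M$ that are at most
$\e$. The matrices $P_\e(M)$ and $P_\e(M^*)$ have the same eigenvalues, all
in $(0,1]$, and $r_\e$ is a smooth version of $N_\e$.

\begin{lemma}\label{lem:gain}
Let $M,E\in\Cnn$.
\begin{enumerate}
\item[(i)] $|\Phi_\e(M+E)-\Phi_\e(M)|\le n\|E\|/\e$. If $\|E\|\le t\e$ with
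$t<1$, then $(1+t)^{-2}P_\e(M)\le P_\e(M+E)\le(1-t)^{-2}P_\e(M)$.
\item[(ii)] The function $\theta\mapsto\Phi_\e(M+\theta E)$ is subharmonic
on $\C$, and
\[
 \mean{\Phi_\e(M+\theta E)}_\theta\ \ge\ \Phi_\e(M)+
 \tfrac12\log\det\big(I+\e^{-2}P_\e(M^*)\,E\,P_\e(M)\,E^*\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Singular values move by at most $\|E\|$, and
$\frac12\log(\sigma^2+\e^2)$ is $1/\e$-Lipschitz in $\sigma$. Also, the norm of
$(Mx,\e x)$ changes by at most $t\e\|x\|\le t\|(Mx,\e x)\|$.

(ii) If $W(\theta)$ is a rectangular matrix polynomial, then $\det W^*W$ is
a sum of squared moduli of polynomials by Cauchy--Binet, so
$\log\det W^*W$ is subharmonic. Put $K=(M^*M+\e^2)^{-1/2}$ and
$K'=(MM^*+\e^2)^{-1/2}$. Then
\[
 \begin{pmatrix}KM^*&\e K\\ \e K'&-K'M\end{pmatrix}
 \begin{pmatrix}M+\theta E\\ \e I\end{pmatrix}K
 =\begin{pmatrix}I+\theta X\\ \theta Y\end{pmatrix},
 \qquad X=KM^*EK,\quad Y=\e K'EK,
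\]
and the first factor is unitary. So for $|\theta|=1$ the difference
$\Phi_\e(M+\theta E)-\Phi_\e(M)$ equals
$\frac12\log\det((I+\theta X)^*(I+\theta X)+Y^*Y)$. This last expression is
subharmonic in $\theta\in\C$. Its mean is therefore at least its value
$\frac12\log\det(I+Y^*Y)$ at $0$.
\end{proof}

We will use that $\det(I+XY)$ is increasing in each of the positive
semidefinite matrices $X,Y$, and that
\begin{equation}\label{eq:log}
 y\le-\log(1-y)\le y\,\big(1-\log(1-y)\big)\qquad(0\le y<1).
\end{equation}

Let $\|A\|\le2$ and $\e\le1/4$, and write $M=A-z$, $P=P_\e(M)$,
$P'=P_\e(M^*)$ and $f(z)=\Phi_\e(M)$. With $G(M)=(M^*M+\e^2)^{-1}M^*$,
differentiation gives
\begin{equation}\label{eq:der}
 \tfrac{d}{dt}\Phi_\e(M+tE)\big|_{t=0}=\Re\tr(G(M)E),\qquad
 \partial_{\bar z}\,G(A-z)=-\e^{-2}PP'.
\end{equation}
Hence $\Delta f=2\pi\varrho$ with $\varrho=\tr(PP')/(\pi\e^2)\ge0$. Let
$\beta=\beta_A$ be the measure with density $\varrho$. We have
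\begin{equation}\label{eq:dens}
 \varrho\le \frac{n}{\pi\e^2},\qquad
 \varrho(z)\le\frac{n}{\pi|z|^4}\quad(|z|\ge4).
\end{equation}
Since $f(z)-n\log|z|\to0$ at infinity, $\beta$ has mass $n$ and
$f(z)=\int\log|z-w|\,d\beta(w)$. It is a smoothed version of the
eigenvalue distribution of $A$.

\subsection{A small family of directions}

From now on $h=p^{-13}$.

\begin{lemma}\label{lem:pauli}
Let $m=2^k$ with $2\le m<2n$. One can cheaply list a multiset $\cZ_m$ of
$p^{O(1)}$ Hermitian unitary $m\times m$ matrices such that, for the mean
over $Z\in\cZ_m$ and all $X,Y$,
\begin{align}
 \Big|\mean{\tr(XZYZ)}_Z-\frac{\tr X\,\tr Y}{m}\Big|&\le h\|X\|_F\|Y\|_F,
 \label{eq:p1}\\
 \mean{|\tr(XZ)|^2}_Z&\le(1/m+hm)\|X\|_F^2.\label{eq:p2}
\end{align}
The identity has frequency at most $m^{-2}+h$ in $\cZ_m$. For every other
$Z\in\cZ_m$ there are explicit $m\times\frac m2$ isometries $U_\pm$ with
$U_\pm U_\pm^*=(I\pm Z)/2$.
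\end{lemma}

\begin{proof}
The Hermitian Pauli matrices $W_u$, $u\in\mathbb F_2^{2k}$, are monomial
unitary matrices. They form an orthogonal basis of $\C^{m\times m}$ with
$W_0=I$, and $W_uW_vW_u=(-1)^{[u,v]}W_v$ for a nondegenerate bilinear form.
By~\cite{AGHP} one can construct, in time polynomial in $k/h$, a multiset of
$O((k/h)^2)$ vectors $u$ on which every nontrivial character has mean of
modulus at most $h$. Let $\cZ_m$ consist of the corresponding $W_u$.
Expanding $X$ and $Y$ in the basis gives~\eqref{eq:p1}. By Fourier
inversion each $u$ has frequency at most $m^{-2}+h$, which
gives~\eqref{eq:p2}. If $Z\ne I$ then $\tr Z=0$, and its eigenspaces have
orthonormal bases made of vectors $e_i$ or $(e_i\pm Ze_i)/\sqrt2$.
\end{proof}

\subsection{Basic routines}

The following is proved in Section~\ref{sec:routines}. All matrices have
order $O(n)$, and the moderate bounds are assumed to be known in advance.

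\begin{proposition}\label{prop:routines}
The following computations are cheap.
\begin{enumerate}
\item[(a)] Approximating $H^{-1}$ when $\|H\|$ and $\|H^{-1}\|$ are
moderate. If $H$ is also positive definite, approximating $\log\det H$ and
finding an upper triangular $R$ such that $R^*R$ approximates $H$.
\item[(b)] Approximating $\mean{\log\det H(\theta)}_\theta$ and
$\mean{H(\theta)^{-1}}_\theta$, when
$H(\theta)=H_0+\theta H_1+\bar\theta H_1^*$ is positive definite with
$\|H(\theta)^{\pm1}\|$ moderate on $|\theta|=1$.
\item[(c)] Approximating the spectral projector of $A$ for a disc
$D(c,\rho)$, when $\|A\|$, $|c|$, $\rho^{\pm1}$ and the resolvent on the
boundary are moderate.
\item[(d)] Approximating an isometry with the same range as an idempotent
$Q$ of moderate norm, given a sufficiently good approximation of $Q$.
\end{enumerate}
\end{proposition}

By (b) we can approximate the mean of $\Phi_\e(A-z)$ over a circle. Apart
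from these routines, our algorithms only form sums and products of moderate
matrices, and compare approximations with thresholds, with a margin whose
inverse is moderate. The matrix being perturbed is always a stored matrix.
Rounding it after an update, or rounding the centre and radius of a circle,
changes our potentials by a moderate multiple of $\mathbf u$, by
Lemma~\ref{lem:gain}(i). This is far below the margins, and we will not
mention such roundings again.

\subsection{Spreading, lifting and splitting}

We perturb $A$ in two stages. The first ensures that no point of the plane
is nearly an eigenvalue of large geometric multiplicity. It also finds discs
that each carry a small part of the spectrum. See Section~\ref{sec:spread}.

\begin{proposition}[{\sf Spread}]\label{prop:spread}
Let $\|A\|\le1$ and $\e=\delta p^{-28}$. One can cheaply compute $A_1$ with
$\|A_1-A\|\le\delta/2$ and
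\[
 \sup_{z\in\C}r_\e(A_1-z)=O(1+n/p^2),
\]
together with $p^{O(1)}$ discs $D(c_j,t_j)$ that cover $D(0,2)$ and satisfy
$|c_j|=O(p)$, $\e p^{-3}\le t_j\le2$ and
$\beta_{A_1}(D(c_j,2pt_j))\le n/(2p)$.
\end{proposition}

The second stage lifts the least singular value of $A-z$ at most points of
prescribed circles. See Section~\ref{sec:lift}.

\begin{proposition}[{\sf Lift}]\label{prop:lift}
Let $\gamma$ be the average of the uniform probability measures on
$p^{O(1)}$ circles with moderate centres and radii. Let $\|A\|\le2$, let
$\tau\in(0,1)$ with $1/\tau$ moderate, and let $k=O_\nu(1)$ be a positive
integer. One can cheaply compute $A'$ with $\|A'-A\|\le\tau$ and
$\tau'=\tau p^{-O_\nu(1)}\le\tau$ such that
\[
 \gamma\{z:\sigma_{\min}(A'-z)\le\tau'\}\le p^{-k}.
\]
\end{proposition}

Together they divide the problem into pieces that are smaller by a factor
$p$. A binary division would not do. Each level raises the tolerance to a
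power, so we can afford only a bounded number of levels.

\begin{algorithm}{\sf Split}
\linea {\bf Input:} $A$ with $\|A\|\le1$, and $\delta$, $p$ as
in~\eqref{eq:p}
\linea
1. Run {\sf Spread}, obtaining $A_1$ and the discs $D(c_j,t_j)$.\\
2. Call {\sf Lift} $\nu+2$ times, narrowing a range of radii about each
$c_j$, to obtain $A_*$ and circles $\Gamma_j$ on which the resolvent of
$A_*$ is moderate.\\
3. Compute the spectral projectors of $A_*$ for these circles and make them
disjoint.\\
4. Compute orthonormal bases of their ranges and restrict $A_*$ to each.
\linea {\bf Output:} $X$ and blocks $B_1,B_2,\dots$
\linea
\end{algorithm}

The details are in Section~\ref{sec:split}, where we prove the following.

\begin{proposition}\label{prop:split}
{\sf Split} is cheap. Its output satisfies
$\|A-X(\bigoplus_jB_j)X^{-1}\|\le\delta$, the norms $\|X\|$ and $\|X^{-1}\|$
are moderate, and each $B_j$ has norm at most $2$ and order at most
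$n/p+C_\nu$, where $C_\nu=O_\nu(1)$.
\end{proposition}

\subsection{The global algorithms}

For a diagonal matrix $D$, let $\gap(D)=\min_{i\ne j}|D_{ii}-D_{jj}|$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. For every
$\eta>0$ there are a constant $C$ and a deterministic algorithm
{\sf Diagonalize} which, given $A\in\Cnn$ with $\|A\|\le1$ and
$\delta\in(0,1/2]$, returns an invertible $V$ and a diagonal $D$ such that
\[
 \|A-VDV^{-1}\|\le\delta,\qquad \|V\|\,\|V^{-1}\|\le(n/\delta)^C,\qquad
 \gap(D)\ge(\delta/n)^C .
\]
It also returns $Q$ and an upper triangular $T$ with $\|Q^*Q-I\|\le\delta$
and $\|A-QTQ^*\|\le\delta$. It performs at most
$Cn^{\omega+\eta}\log^c(n/\delta)$ operations with $C\log(n/\delta)$ bits of
precision.
\end{theorem}

\begin{proof}
Let $c$ be an absolute exponent such that all the cheap computations below
cost $O_\nu(p^c)\MM(n)$. Take $\nu=\lceil2c/\eta\rceil$ and
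$p=\lceil\max\{p_0,\,n^{1/\nu},\,C'\log(1/\delta)\}\rceil$, with $C'$ large
in terms of $\nu$. Then $p^c=O_\nu(n^{\eta/2}+\log^c(1/\delta))$, and
moderate quantities are at most $(n/\delta)^{O_\nu(1)}$.

\emph{Recursion.} Put $\delta_0=\delta/8$. At level $i$, apply {\sf Split}
with tolerance $\delta_i$ to each current block of order greater than
$2C_\nu+1$, and divide the new blocks by $2$. Let $K_i$ be the moderate bound
for $\|X\|\|X^{-1}\|$ at this level and put $\delta_{i+1}=\delta_i/(4K_i)$.
After $\nu$ levels every block has order at most $n/p^\nu+2C_\nu\le2C_\nu+1$.
All $1/\delta_i$ are moderate, so~\eqref{eq:p} holds at every level if $C'$
and $p_0$ are large. Each level is cheap because $\sum\MM(n_j)\le\MM(n)$
when $\sum n_j\le n$.

\emph{Small blocks.} Let $B$ have order $k=O_\nu(1)$, norm at most $1$ and
tolerance $\delta_i$. The discriminant of the characteristic polynomial of
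$B+t\diag(1,\dots,k)$ is a polynomial in $t$ of degree $d=k(k-1)$, with
leading coefficient of modulus at least $1$. By interpolation, its modulus
is at least $\delta_i^d/O_\nu(1)$ at one of $d+1$ equally spaced points of
$[0,\delta_i/(2k)]$. Choose a point where it is nearly largest. The
eigenvalue gaps then have moderate inverses, so the spectral projectors are
moderate by Lagrange's formula. Approximate the eigenvalues by Weyl's
subdivision method~\cite{Pan}, which in bounded degree takes
$O_\nu(\log(p/\delta))$ operations and bits. The normalized largest columns
of the projectors form a moderately conditioned eigenbasis. This
diagonalizes $B$ with error at most $\delta_i$.

\emph{Assembly.} The errors $e_i$ at level $i$ satisfy
$e_i\le\delta_i+2K_ie_{i+1}$, so $e_i\le2\delta_i$ and $e_0\le\delta/4$. The
matrix $V$ is a product of $\nu+1$ block diagonal factors, so
$\|V\|\|V^{-1}\|\le K$ with $K$ moderate. Put $g=\delta/(8nK)$. Round the real
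part of each $D_{jj}$ to a multiple of $ng$ and add $jg$. This makes
$\gap(D)\ge g$ and adds at most $\delta/4$ to the error.

Finally, let $R^*R$ approximate $V^*V$ as in
Proposition~\ref{prop:routines}(a). Then $Q=VR^{-1}$ is as close to unitary
as we wish, $T=RDR^{-1}$ is upper triangular, and $QTQ^{-1}=VDV^{-1}$. We
approximate $Q$ and the upper triangle of $T$.
\end{proof}

We turn to the eigenpairs of $A$ itself. For an eigenpair $(\lambda,v)$ let
$A_{\lambda,v}$ be the compression of $A-\lambda$ to $v^\perp$. Put
$\mu=\|A\|_F\|A_{\lambda,v}^{-1}\|$, and let $\mum(A)$ be the largest $\mu$
over all eigenpairs. We use the following results of~\cite{ABBCS}, where
matrices have Frobenius norm $1$ in (F1)--(F3) and eigenvectors are compared
by their angle.
\begin{itemize}
\item[(F1)] $\mu\ge1/\sqrt2$. The spectral projector of $\lambda$ has norm
at most $\sqrt{1+\mu^2}$. Along a path of matrices of unit speed, an
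eigenpair moves with speed at most $\sqrt6\,\mu$ (Lemma~2.6,
Propositions~3.3 and~2.7).
\item[(F2)] If $\|A-A'\|_F\le1/(100\mum^2(A))$, then $\mum(A')$ is within a
factor $2$ of $\mum(A)$ (Corollary~2.9).
\item[(F3)] Every point within $1/(5\mu)$ of an eigenpair is an approximate
eigenpair associated with it (Theorem~2.12).
\item[(F4)] If $A-\hat A$ has independent $\mathcal N_\C(0,\sigma^2)$ entries,
then $\mathbb E\,(\mum^2(A)/\|A\|_F^2)\le n^2/\sigma^2$ (Theorem~2.14, summed
over the eigenpairs).
\end{itemize}
Let $c_0>0$ be a small absolute constant.

\begin{algorithm}{\sf Certified\_Eigenpairs}
\linea {\bf Input:} $A\in\Cnn$, scaled so that $\|A\|_F=1$
\linea
for $\delta=2^{-2},2^{-4},2^{-8},\dots$ do\\
\hspace*{1cm}$(V,D):=\mathsf{Diagonalize}(A,\delta)$\\
\hspace*{1cm}$\chi:=\sum_j\|Ve_j\|\,\|e_j^*V^{-1}\|/\gap(D)$\\
\hspace*{1cm}if $\sqrt n\,\delta\chi^2\le c_0$ then return the pairs
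$(D_{jj},Ve_j)$
\linea {\bf Postconditions:} Halts if $A$ has distinct eigenvalues. The
output consists of approximate eigenpairs of $A$ associated with $n$ different
eigenpairs.
\linea
\end{algorithm}

\begin{theorem}\label{thm:smale}
Algorithm {\sf Certified\_Eigenpairs} satisfies its postconditions. For every
$\eta>0$ it can be run with $O(n^{\omega+\eta}\log^c(2n\mum(A)))$ operations
and $O(\log(2n\mum(A)))$ bits. Its average cost on standard Gaussian
matrices is $O(n^{\omega+\eta})$. For Gaussian perturbations of variance
$\sigma^2\le1$ of any $\hat A$ with $\|\hat A\|_F=1$, truncated as
in~\cite{ABBCS} or not, its expected cost is
$O(n^{\omega+\eta}\log^c(2/\sigma))$. The implied constants depend only on
$\eta$.
\end{theorem}

\begin{proof}
Let $A'=VDV^{-1}$, with eigenvalues $\lambda_j$ and spectral projectors
$\Pi_j$. Then $\chi=\sum_j\|\Pi_j\|/\gap(D)\ge2/3$, and it is enough to know
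$\chi$ within a factor $2$. The inverse of $A'_{\lambda_i,v_i}$ is the
compression of $\sum_{j\ne i}\Pi_j/(\lambda_j-\lambda_i)$ to $v_i^\perp$. So
$\mum(A')\le\|A'\|_F\,\chi$.

Suppose the test is passed. Then $A'/\|A'\|_F$ is within $2\sqrt n\delta$ of
$A$. By (F2), $\mum=O(\chi)$ along the arc joining them. By (F1), the output
pairs are within $O(\sqrt n\,\delta\chi)=O(c_0/\chi)$ of $n$ different
eigenpairs of $A$, and (F3) applies.

Conversely, let $\delta$ be at most a small constant times
$(n\mum(A))^{-5}$. Then $\mum(A')\le2\mum(A)$ by (F2). The numbers
$\lambda_j-\lambda_i$, $j\neq i$, are eigenvalues of $A'_{\lambda_i,v_i}$, so
$\gap(D)\ge\|A'\|_F/\mum(A')$. With (F1) this gives $\chi=O(n\mum^2(A))$, and
the test is passed. The costs of the rounds grow geometrically, which proves
the first bound.

By (F4) and Cauchy--Schwarz, $\mathbb E\,\mum\le2n^2/\sigma$ when
$\|\hat A\|_F\le1$ and $\sigma\le1$. Truncation at most doubles the
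density~\cite[Lemma~2.16]{ABBCS}. As $\log^cx$ is concave for $x\ge e^c$,
Jensen's inequality gives $\mathbb E\log^c(2n\mum)=O(\log^c(2n/\sigma))$. Use
$\eta/2$ in place of $\eta$ to absorb the powers of $\log n$.
\end{proof}

\begin{remark}\label{rem:opt}
Diagonalization is at least as hard as approximate multiplication. Let
$\|X\|,\|Y\|\le1$, let $D_l=\diag(l+\frac{j}{2n})_{j\le n}$, and let
$Y'=YD_3-D_2Y$. The matrix
$\left(\begin{smallmatrix}D_1&X&0\\0&D_2&Y'\\0&0&D_3\end{smallmatrix}\right)$
has $\mum=n^{O(1)}$. Its eigenvector for $d=(D_3)_{jj}$ is
$((d-D_1)^{-1}XYe_j,\,Ye_j,\,e_j)$. So a diagonalization with backward error
$\delta$ yields $XY$ within $n^{O(1)}\delta$ in $O(n^2)$ further operations.
\end{remark}

\section{Proof of Proposition~\ref{prop:routines}}\label{sec:routines}

Below, $K$ is the given moderate bound and $e$ bounds the error of one step.
We take $1/e$ moderate but sufficiently large.

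\emph{(a)} Since $H^{-1}=(H^*H)^{-1}H^*$, we may assume $H$ is positive
definite. Iterate $X\mapsto X(2I-HX)$ from $X=I/K$. The residual $I-HX$
initially has norm at most $1-K^{-2}$, and each step squares it up to an
error $e$. While it has norm at most $1$ we have $\|X\|\le2K$, so $e$ is a
moderate multiple of $\mathbf u$. After $O(\log(K/e))$ steps the residual is
$O(e)$.

For the factorization, split
$H=\left(\begin{smallmatrix}H_1&B\\B^*&H_2\end{smallmatrix}\right)$ in halves.
Factor $H_1\approx R_1^*R_1$ recursively, approximate $R_{12}=R_1^{-*}B$, and
factor $H_2-R_{12}^*R_{12}$ recursively. Each local error is equivalent to
perturbing a block of $H$ by at most $e$, so the errors add up to $O(ne)$. The
matrices encountered are Schur complements of principal submatrices of the
perturbed $H$, so their spectra lie in $[1/(2K),2K]$. The diagonal of $R$ gives
$\log\det H$, with scalar logarithms computed by range reduction and a power
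series.

\emph{(b)} Put $S=\theta H_1+\bar\theta H_1^*$ and
$H'(\theta^2)=H_0-SH_0^{-1}S$. Then $H'$ has the same form as $H$, and its
coefficients require one inversion and $O(1)$ products. The matrix
$\left(\begin{smallmatrix}H_0&S\\S&H_0\end{smallmatrix}\right)$ is unitarily
equivalent to $H(\theta)\oplus H(-\theta)$, whence
\[
 H'(\theta^2)^{-1}=\tfrac12\big(H(\theta)^{-1}+H(-\theta)^{-1}\big),\qquad
 \mean{\log\det H}=\tfrac12\log\det H_0+\tfrac12\mean{\log\det H'} .
\]
The first identity shows that $H'$ inherits the bounds of $H$, and that
$H\mapsto H'$ is monotone and homogeneous. So relative errors $1\pm e$ in the
Loewner order accumulate to $(1\pm e)^k$ in $k$ steps. After $k$ steps the
remaining term in $\mean{\log\det H}$ is $O(2^{-k}n\log K)$. Moreover,
$H^{(k)}(1)^{-1}$ is the mean of $H^{-1}$ over the $2^k$-th roots of unity,
and $H^{-1}$ has a moderate Lipschitz constant. Thus
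$k=O_\nu(\log(p/\delta))$ suffices.

\emph{(c)} Let $R(\theta)=(I-\bar\theta(A-c)/\rho)^{-1}$, whose mean is the
projector. For
$L=\left(\begin{smallmatrix}R^{-1}&-I\\0&I\end{smallmatrix}\right)$, the upper
right block of $(L^*L)^{-1}$ is $R$. Apply (b) to $L^*L$.

\emph{(d)} We have $(Q+Q^*-I)^2=I+(Q-Q^*)^*(Q-Q^*)\ge I$, and
$\Pi=Q(Q+Q^*-I)^{-1}$ is the orthogonal projector onto the range of $Q$. So we
may start from an approximation of $\Pi$ with error $\xi$. We recurse on the
order, the case of order $1$ being trivial.

Let $H=2\Pi-I$ and $J=\diag(I,-I)$, with blocks of nearly equal size. The
Hermitian matrix $S=(HJ+JH)/2$ is block diagonal and commutes with $H$ and
$J$. Let $t\in[-\frac12,\frac12]$ not be an eigenvalue of $S$. Then
$H'=J\sign(S-t)$ is a block diagonal Hermitian involution, and
\[
 (H-H')^2=2I-2S\sign(S-t)\le3I .
\]
So the block diagonal projector $\Pi'=(I+H')/2$ satisfies
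$\|\Pi-\Pi'\|\le\sqrt3/2$. It has the rank of $\Pi$, and $\|\Pi x\|\ge\|x\|/2$
on its range.

We choose $t$ using the stored approximation $\hat S$ of $S$. Start with
$(t,w)=(0,\frac12)$ and consider the $64$ points $t_i=t+iw/64$,
$-32\le i<32$. The mean of $r_{w/64}(\hat S-t_i)$ is at most
$r_w(\hat S-t)/8$. Indeed, an eigenvalue $x$ with $|x-t|\le w$ contributes at
least $1/2$ to $r_w$ and at most $4/64$ to the mean, while for $|x-t|>w$ we
have $|x-t_i|\ge|x-t|/2$. Move to a nearly best $t_i$, divide $w$ by $64$, and
repeat. After $O(\log n)$ steps $r_w(\hat S-t)<1/2$, so $t$ is at distance
$n^{-O(1)}$ or more from the spectrum of $\hat S$.

The exact projector $\Pi''=(I+J\sign(\hat S-t))/2$ is within $n^{O(1)}\xi$ of
$\Pi'$. By (c) we approximate it within $\xi$. Thus the two recursive calls, on
the blocks of $\Pi''$, receive inputs of the same accuracy $\xi$, and nothing is
lost from one level to the next. We only need their outputs $X_1,X_2$ within
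$0.01$ of isometries with the correct ranges. Then $Y=\Pi(X_1\oplus X_2)$ spans
the range of $\Pi$ and has singular values in $[0.4,1.1]$. The iteration
$Y\mapsto Y(3I-Y^*Y)/2$ preserves the range and converges quadratically to an
isometry. It needs $O(\log\log(1/\xi))$ steps, each amplifying errors by
$O(1)$. The output error is $\xi\log^{O(1)}(1/\xi)$. \qed

\section{Proof of Proposition~\ref{prop:spread}}\label{sec:spread}

In this section $\e=\delta p^{-28}$, so $\log(1/\e)\le2p$, and $\|A\|\le2$. We
will increase the \emph{energy}
\[
 \cE(A)=\int f\,d\beta=\iint\log|z-w|\,d\beta(z)\,d\beta(w).
\]
By~\eqref{eq:dens} and $f\ge n\log\e$, we have $|\cE(A)|=O(pn^2)$.

\subsection{Locating the mass}

Let $F(c,t)=\int\log\max\{t,|w-c|\}\,d\beta(w)$ be the mean of $f$ on the circle
$|z-c|=t$. We can cheaply approximate
\[
 J(c,t)=F(c,2t)-F(c,t)=\int\varphi\Big(\frac{w-c}t\Big)d\beta(w),\qquad
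 \varphi(x)=\log\frac{\max\{2,|x|\}}{\max\{1,|x|\}} .
\]
Note that $\beta(D(c,t))\le J(c,t)/\log2\le\beta(D(c,2t))$.

\begin{lemma}\label{lem:heavy}
Let $q$ be a power of two with $p\le q\le p^{O(1)}$. For all powers of two
$t\le q$ one can cheaply compute a set $S_t\subset t\Z[i]$ of $O(q)$ points of
modulus $O(q)$ that contains every $c\in t\Z[i]$ with
$\beta(D(c,4t))\ge n/q$. Moreover $0\in S_q$, and $S_t=\emptyset$ for
$t\le\e/q$.
\end{lemma}

\begin{proof}
Call such points $c$ heavy. By~\eqref{eq:dens} we may take
$S_q=q\Z[i]\cap D(0,5q)$. If $c$ is heavy at scale $t<q$, the nearest point of
$2t\Z[i]$ is heavy at scale $2t$. So we examine the points of $t\Z[i]$ within
$2t$ of $S_{2t}$. We compute $J(c,4t)$ within $n/(10q)$ and keep $c$ if the
result is at least $n/(2q)$. Heavy points are kept, and every point kept has
$\beta(D(c,8t))\ge n/(2q)$. These discs have bounded overlap, so there are
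$O(q)$ of them. By~\eqref{eq:dens} there are none when $t\le\e/q$.
\end{proof}

\begin{lemma}\label{lem:energy}
For $q$ as above, one can cheaply compute $\cE(A)$ with error $O(pn^2/q)$, up to
an additive constant that does not depend on $A$.
\end{lemma}

\begin{proof}
Write $\psi(|x|)=(\varphi*\varphi)(x)$. This function is Lipschitz and vanishes
beyond $4$. For all $x>0$,
\[
 \int_0^q\psi(x/t)\,\frac{dt}t=\int_{x/q}^\infty\psi(y)\,\frac{dy}y
 =\psi(0)\log(q/x)+c_1+O(x/q),
\]
with an absolute constant $c_1$. Integrate this with $x=|z-w|$ against
$\beta\otimes\beta$, and use $\iint|z-w|\,d\beta\,d\beta=O(n^2)$. We get
\[
 \int_0^q\!\!\int_\C J(c,t)^2\,\frac{dc\,dt}{t^3}
 =-\psi(0)\,\cE(A)+n^2(\psi(0)\log q+c_1)+O(n^2/q),
\]
where $dc$ is area measure. It remains to evaluate the left side. For each $t$
we have $\int J\,dc/t^2=O(n)$. Since $J=O(nt^2/\e^2)$, the range $t\le\e/q$
contributes $O(n^2/q^2)$.

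Consider one of the $O(p)$ remaining dyadic ranges $t_0/2\le t\le t_0$. Tile the
plane by squares of side $t_0$ centred on $t_0\Z[i]$. On squares whose centre is
not in $S_{t_0}$ we have $J\le n/q$, so together they contribute $O(n^2/q)$. On
each of the other $O(q)$ squares, $J$ is bounded by $n$ and is
$O(n)$-Lipschitz in $(c/t_0,t/t_0)$. A Riemann sum of mesh $q^{-2}$ in these
variables has error $O(n^2/q^2)$ per square.
\end{proof}

\subsection{The gain in energy}

Let $m$ be the power of two with $n\le m<2n$. For $Z\in\cZ_m$ let $\tilde Z$ be
its leading $n\times n$ block. Put $r=\tr P$ and $s=\|P\|$, which are functions
of $z$, and
\[
 \Theta(A)=\int(r^2-s^2)\,d\beta .
\]

\begin{lemma}\label{lem:egain}
The mean of $\cE(A+\theta h\e\tilde Z)-\cE(A)$ over $Z\in\cZ_m$ and $|\theta|=1$
is at least $h^2\Theta(A)/m-O(h^3n^2)$.
\end{lemma}

\begin{proof}
Let $E=h\e\tilde Z$ and $w(z)=\Phi_\e(M+\theta E)-\Phi_\e(M)$, where $M=A-z$. At
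infinity $w=O(|z|^{-1})$ and $\nabla w=O(|z|^{-2})$. Since
$\Delta w=2\pi(\beta_{A+\theta E}-\beta_A)$,
\begin{equation}\label{eq:ediff}
 \cE(A+\theta E)-\cE(A)=\int w\,d(\beta_A+\beta_{A+\theta E})
 =2\int w\,d\beta_A-\frac1{2\pi}\|\nabla w\|_2^2,
\end{equation}
where $\|\cdot\|_2$ is the norm of $L^2(\C)$.

By Lemma~\ref{lem:gain}(ii),
$2\mean{w}_\theta\ge(h^2-h^4)\tr(P'\tilde ZP\tilde Z^*)$. By~\eqref{eq:p1},
applied to $P'\oplus0$ and $P\oplus0$, the mean of this trace is at least
$r^2/m-hr$. So the first term on the right of~\eqref{eq:ediff} has mean at least
\begin{equation}\label{eq:first}
 \frac{h^2}m\int r^2\,d\beta-O(h^3n^2).
\end{equation}

For the second term put $g_t(z)=\tr(G(M+t\theta E)E)$. By~\eqref{eq:der},
\[
 w=\Re\,\theta\!\int_0^1g_t\,dt,\qquad
 \partial_{\bar z}g_t=-\frac h\e\tr(P_tP_t'\tilde Z),
\]
where $P_t,P_t'$ correspond to $M+t\theta E$. For a function $g$ that decays
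like $w$, integration by parts gives $\|\partial_zg\|_2=\|\partial_{\bar z}g\|_2$.
Hence $\|\nabla g\|_2=2\|\partial_{\bar z}g\|_2$.

By Lemma~\ref{lem:gain}(i), $P_t=P^{1/2}(I+X)P^{1/2}$ with $\|X\|=O(h)$, and
likewise for $P'_t$. Therefore
$\|P_tP_t'-PP'\|_F=O(h)\|P^{1/2}P'^{1/2}\|_F$. Also
$\|P^{1/2}P'^{1/2}\|_F^2=\pi\e^2\varrho$ and $\|\tilde Z\|_F\le\sqrt n$. It follows
that $\|\nabla g_0\|_2=O(hn)$ and $\|\nabla(g_t-g_0)\|_2=O(h^2n)$. As $g_0$ does
not depend on $\theta$,
\[
 \frac1{2\pi}\mean{\|\nabla w\|_2^2}_\theta
 =\frac1{4\pi}\|\nabla g_0\|_2^2+O(h^3n^2)
 =\frac{h^2}{\pi\e^2}\int_\C|\tr(PP'\tilde Z)|^2+O(h^3n^2).
\]
Now use~\eqref{eq:p2} and
$\|PP'\|_F^2=\tr(P^2P'^2)\le s^2\tr(PP')=\pi\e^2s^2\varrho$. The mean over $Z$ is
at most $(h^2/m)\int s^2\,d\beta+O(h^3n^2)$. Subtract this
from~\eqref{eq:first}.
\end{proof}

\begin{lemma}\label{lem:sup}
If $\Theta(A)\le n^3p^{-12}$, then $\sup_zr_\e(A-z)=O(1+n/p^2)$.
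\end{lemma}

\begin{proof}
Let $u(z)=\Phi_{2\e}(A-z)-\Phi_\e(A-z)=\sum_i\frac12\log(1+3x_i)$, where the
$x_i$ are the eigenvalues of $P$. The $i$th term lies between $x_i\log2$ and
$\min\{\frac32x_i,\log2\}$. So $r\le u/\log2$, and $v=\max\{u-\log2,0\}$
satisfies $v\le\frac32(r-s)$. The function $v$ is $(2n/\e)$-Lipschitz and
vanishes for $|z|\ge4\sqrt n$. Since $-\Delta u\le2\pi\varrho$ and
$(r-s)^2\le r^2-s^2$,
\[
 \|\nabla v\|_2^2=-\int_\C v\,\Delta u\le2\pi\int v\,d\beta
 \le3\pi\sqrt{n\Theta(A)}=O(n^2p^{-6}).
\]
Let $v(z_0)>0$. The mean of $v$ on the circle of radius $\e/n$ about $z_0$ is at
least $v(z_0)-2$, and on the circle of radius $8\sqrt n$ it is $0$. By
Cauchy--Schwarz in polar coordinates, the two means differ by at most
$\|\nabla v\|_2\log^{1/2}(8n^{3/2}/\e)=O(np^{-5/2})$.
\end{proof}

\subsection{The routine {\sf Spread}}

The candidates for the next matrix are $A+\theta h\e\tilde Z$, with $Z\in\cZ_m$
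and $\theta$ a $p^{26}$-th root of unity. By the first equality
in~\eqref{eq:ediff} and Lemma~\ref{lem:gain}(i), the energy is
$2hn^2$-Lipschitz in $\theta$. So restricting $\theta$ in this way costs
$O(n^2p^{-39})$. By Lemma~\ref{lem:egain}, if $\Theta(A)>n^3p^{-12}$ then some
candidate gains at least $n^2p^{-38}/3$.

Estimate all the gains within $n^2p^{-38}/12$ by Lemma~\ref{lem:energy}. If some
estimate is at least $n^2p^{-38}/4$, move to that candidate and repeat.
Otherwise stop. Each move gains at least $n^2p^{-38}/6$, so there are at most
$p^{40}$ moves. Their total size is at most $p^{40}h\e=\delta/p$. The final
matrix $A_1$ satisfies the hypothesis of Lemma~\ref{lem:sup}.

To find the discs, apply Lemma~\ref{lem:heavy} to $A_1$ with $2p\le q<4p$. For
$z\in D(0,2)$ let $c_t$ be a nearest point of $t\Z[i]$, and take the largest $t$
with $c_t\notin S_t$. Then $t<q$, $c_{2t}\in S_{2t}$ and $|c_t-c_{2t}|\le3t$. So
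$D(0,2)$ is covered by the $O(p^2)$ discs $D(c,t)$ with
$c\in t\Z[i]\setminus S_t$ within $3t$ of $S_{2t}$. They satisfy
$\beta(D(c,4t))<n/(2p)$ and $\e/(2q)\le t\le q/2$. Cover each of them by
$O(p^2)$ discs of radius $t/p$ centred in it. These are the discs $D(c_j,t_j)$.
\qed

\section{Proof of Proposition~\ref{prop:lift}}\label{sec:lift}

Put $a=p^{-k}$, $L=8n^2$ and $\Lambda=p^{k+2\nu+10}$. Integrals in this section
are with respect to $\gamma$ unless stated otherwise. The proposition follows by
applying the next lemma $\nu+k$ times. We start with $b=p^\nu$ and replace
$(\tau,b)$ by $(\e,b/p)$ each time.

\begin{lemma}\label{lem:pass}
Suppose that $\|A_0\|\le3$ and $\int N_\tau(A_0-z)\le b$, where $b\ge a$. Let
$\e=\tau\Lambda^{-2\nu-4}$. One can cheaply compute $A$ with
$\|A-A_0\|\le\tau/\Lambda$ and $\int N_\e(A-z)\le b/p$.
\end{lemma}

We will increase $\cF(A)=\int\Phi_\e(A-z)$. There is little room to do so. If
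$\|A-A_0\|\le\tau/\Lambda$, a singular value of $A_0-z$ that is at most $\tau$
changes $\Phi_\e$ by at most $\log(3\tau/\e)$, and any other changes it by at most
$2/\Lambda$. Hence
\begin{equation}\label{eq:range}
 |\cF(A)-\cF(A_0)|\le b\log(3\tau/\e)+2n/\Lambda=O_\nu(b\log p).
\end{equation}
We need a step that gains $b/p^{O(1)}$. A Pauli matrix acts too weakly on
near-kernels whose dimension is much smaller than $n$. So we first compress
$\C^n$ to a dimension comparable to theirs, by repeated halving.

\subsection{Halving the dimension}

Let $\#(X,t)$ be the number of eigenvalues of a Hermitian matrix $X$ that are at
least $t$.

\begin{lemma}\label{lem:halve}
Let $0\le X\le I$ have order $m$, let $Z\in\cZ_m\setminus\{I\}$, and put
$X_\pm=U_\pm^*XU_\pm$ and $R=LX(I+LX)^{-1}$. Define
\[
 \mathcal D=2\log\det(I+LX)-\log\det(I+2LX_+)-\log\det(I+2LX_-).
\]
Then $0\le\mathcal D\le(1+\log(1+L))\tr(RZRZ)$, and
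$\#(X_+,t/4)\ge\#(X,t)-16\mathcal D$ for all $t\ge1/L$.
\end{lemma}

\begin{proof}
Put $T=R^{1/2}ZR^{1/2}$. Then
\[
 \det(I+2LX_\pm)=\det\big(I+LX^{1/2}(I\pm Z)X^{1/2}\big)=\det(I+LX)\det(I\pm T),
\]
so $\mathcal D=-\log\det(I-T^2)$. Since $\|T\|\le L/(1+L)$,
inequality~\eqref{eq:log} gives $\tr T^2\le\mathcal D\le(1+\log(1+L))\tr T^2$.

Let $\Pi$ be the spectral projector of $X$ for $[t,\infty)$. Then $\Pi\le2R$, so
$\|\Pi Z\Pi\|_F^2\le4\tr T^2\le4\mathcal D$. Thus $\Pi Z\Pi$ has at most
$16\mathcal D$ eigenvalues below $-1/2$. Finally $X_+\ge tU_+^*\Pi U_+$, and the
latter has the same nonzero eigenvalues as $t\,\Pi(I+Z)\Pi/2$.
\end{proof}

\subsection{Finding a direction}

\begin{lemma}\label{lem:dir}
Let $\|A-A_0\|\le\tau/\Lambda$. One can cheaply list $p^{O(1)}$ matrices $E$ of
norm at most $\e\Lambda^{2\nu+1}$ with the following property. If
$\int N_\e(A-z)>b/p$, then one of them satisfies
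\[
 \mean{\cF(A+\theta E)}_\theta\ge\cF(A)+bp^{-6}/64 .
\]
\end{lemma}

\begin{proof}
Write $M=A-z$ and $\e_j=\e\Lambda^j$.

\emph{The list.} For each $j\in\{0,\dots,\nu\}$ do the following. Put
$P=P_{\e_j}(M)$ and $P'=P_{\e_j}(M^*)$. Start with the $n\times m$ matrix
$B=(I\ \,0)$, where $m$ is the power of two with $n\le m<2n$. While $m>p^{j+4}$,
let $\mathcal D$ and $\mathcal D'$ be the quantities of Lemma~\ref{lem:halve} for
$X=B^*PB$ and $X=B^*P'B$. Choose $Z\in\cZ_m\setminus\{I\}$ minimizing
$\int(\mathcal D+\mathcal D')$ up to $ap^{-3}$, and replace $(B,m)$ by $(BU_+,m/2)$.
These integrals are cheap by Proposition~\ref{prop:routines}(b), because
\[
 \det(I+xB^*PB)=\frac{\det(M^*M+\e_j^2+x\e_j^2BB^*)}{\det(M^*M+\e_j^2)},
\]
and similarly for $P'$. When the loop ends, add to the list the matrices
\[
 E=\e L\Lambda^{2j}BZB^*,\qquad Z\in\cZ_m .
\]

\emph{The right scale.} Suppose $\int N_\e(M)>b/p$. For $0\le j\le\nu+1$ put
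\[
 N_j(z)=N_{\e_j}(M),\qquad a_j=\int_{\{N_j\ge p^j\}}N_j .
\]
Then $N_j\le N_\tau(A_0-z)$, so $\int N_j\le b$. Moreover $a_0>b/p$ and
$a_{\nu+1}=0$. Let $j\le\nu$ be the first index with $a_{j+1}\le a_jp^{-1/\nu}$.
Then $a_j\ge a_0p^{-j/\nu}\ge b/p^2$. We analyse the run with this $j$.

\emph{Little is lost in halving.} Consider one halving step, and let $R$ belong to
$B^*PB$ or $B^*P'B$. We have $\|B\|\le1$, and $P$ and $P'$ have at most $N_{j+1}$
eigenvalues above $\Lambda^{-2}$. Therefore
\[
 \tr R\le N_{j+1}+nL\Lambda^{-2}\le N_{j+1}+ap^{-3}.
\]
Where $N_{j+1}\ge p^{j+1}$ we use $\tr(RZRZ)\le\tr R$. Elsewhere
$\tr R\le p^{j+1}<mp^{-3}$, and~\eqref{eq:p1} gives
$\mean{\tr(RZRZ)}_Z\le(p^{-3}+h)\tr R$. Thus
\[
 \int\mean{\tr(RZRZ)}_Z\le a_{j+1}+3bp^{-3}\le4a_jp^{-1/\nu}.
\]
Excluding $Z=I$ at most doubles this mean. By Lemma~\ref{lem:halve}, the chosen $Z$
satisfies $\int(\mathcal D+\mathcal D')=O(a_jp^{-1/\nu}\log 2n)$. Let $w(z)$ be the
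sum of $16(\mathcal D+\mathcal D')$ over all the halving steps. Since $n\le p^\nu$,
\[
 \int w=O(a_jp^{-1/\nu}\log^22n)\le a_j/4 .
\]
Initially $B^*PB$ and $B^*P'B$ have $N_j$ eigenvalues that are at least $1/2$. After
$i$ halvings the threshold has become $4^{-i}/2\ge1/L$. So at the end each of them
has at least $N_j-w$ eigenvalues that are at least $1/L$.

\emph{The gain.} Let $\Omega=\{z:N_j\ge p^j,\ w\le N_j/2\}$. Then
$\int_\Omega N_j\ge a_j-2\int w\ge a_j/2$. For $z\in\Omega$ there are orthogonal
projectors $\Pi,\Pi'$ of rank $l=\lceil N_j/2\rceil$ with $LB^*PB\ge\Pi$ and
$LB^*P'B\ge\Pi'$. Also $P_\e(M)\ge\Lambda^{-2j}P$ and $P_\e(M^*)\ge\Lambda^{-2j}P'$.
By Lemma~\ref{lem:gain}(ii),
\[
 \mean{\Phi_\e(M+\theta E)}_\theta-\Phi_\e(M)
 \ge\tfrac12\log\det(I+\Pi'Z\Pi Z)\ge\tfrac14\tr(\Pi'Z\Pi Z).
\]
As $l/m\ge p^{-4}/2$, the mean over $Z$ is at least
$\frac14l(l/m-h)\ge N_jp^{-4}/32$ by~\eqref{eq:p1}. For $z\notin\Omega$ the left side
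is nonnegative, again by Lemma~\ref{lem:gain}(ii). Integrating, the mean gain is at
least $a_jp^{-4}/64\ge bp^{-6}/64$.
\end{proof}

\subsection{Choosing the phase}

\begin{lemma}\label{lem:quad}
Let $g$ be subharmonic near $D(0,4)$, with $|g|\le K$ and Lipschitz constant at most
$K\Gamma$ on that disc, where $\Gamma\ge1$. Then its mean over the $q$-th roots of
unity is $\mean{g}_\theta+O(K\log(4\Gamma q)/q)$.
\end{lemma}

\begin{proof}
By Jensen's formula, the Riesz measure $\kappa$ of $g$ on $D(0,3)$ has mass $O(K)$.
Let $g_\xi(\theta)$ be the mean of $g$ on the circle of radius $\xi=1/(2\Gamma q)$
about $\theta$. Then $|g_\xi-g|\le K/q$. On $D(0,2)$,
\[
 g_\xi(\theta)=H(\theta)+\int\log\max\{\xi,|\theta-w|\}\,d\kappa(w)
\]
with $H$ harmonic. The integral, and hence $H$, is $O(K\log(2/\xi))$ there. The same
bound follows for $\nabla H$ on the unit circle. The kernel is unimodal on that
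circle, with total variation $O(\log(2/\xi))$. So $g_\xi$ has total variation
$O(K\log(2/\xi))$, and the Riemann sum errs by at most $1/q$ times this.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pass}]
Start with $A=A_0$. The candidates are $A+\theta E$, with $E$ from
Lemma~\ref{lem:dir} and $\theta$ a $p^7$-th root of unity. Estimate their gains in
$\cF$ within $bp^{-6}/512$. If some estimate is at least $3bp^{-6}/512$, move to that
candidate and repeat. Otherwise stop.

Each move gains at least $bp^{-6}/256$ and has size at most $\tau\Lambda^{-3}$.
By~\eqref{eq:range} there are fewer than $p^7$ moves, and throughout
$\|A+\theta E-A_0\|\le\tau/\Lambda$ for $|\theta|\le4$.

Suppose that $\int N_\e(A-z)>b/p$, and let $E$ be the direction given by
Lemma~\ref{lem:dir}. Lemma~\ref{lem:quad} applies to
$g(\theta)=\cF(A+\theta E)-\cF(A_0)$ with $K=O_\nu(b\log p)$ and
$\Gamma=p^{O_\nu(1)}$. The discretization error is $O_\nu(bp^{-7}\log^2p)$. So some
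candidate gains at least $bp^{-6}/128$, and the procedure does not stop at $A$.
\end{proof}

\section{Proof of Proposition~\ref{prop:split}}\label{sec:split}

Let $A_1$, $\e$ and $D(c_j,t_j)$ be as in Proposition~\ref{prop:spread}. For
$s\in[0,\frac12]$ let $\Gamma_j(s)$ be the circle with centre $c_j$ and radius
$t_je^s$. Put
\[
 K=4p+2,\qquad d=\tfrac12K^{-\nu-1},\qquad a=\big(d/(np^3)\big)^2 .
\]

\subsection{Circles that avoid the spectrum}

We call {\sf Lift} $\nu+2$ times, each time on the matrix returned by the previous
call. We take $k=O_\nu(1)$ so large that the exceptional set has relative measure at
most $a$ on each single circle. The first call uses $\tau=\e/(4n)$. If a call returns
$\tau'$, the next one uses $\tau=a\tau'/(4n)$. Let $A_*$ be the final matrix and
$\lambda_1,\dots,\lambda_n$ its eigenvalues. Then $\|A_*-A_1\|\le\e/(2n)$, and all the
thresholds are of the form $\e p^{-O_\nu(1)}$.

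The mean of $\log|\det(A_*-z)|$ over $\Gamma_j(s)$ is
\[
 \ell_j(s)=\sum_i\log\max\{t_je^s,|\lambda_i-c_j|\}.
\]
This function is convex, and its slope counts the eigenvalues inside $\Gamma_j(s)$.
Although $A_*$ is only known at the end, each call reveals $\ell_j$ on the circles it
treats.

Indeed, suppose a call returns $(A',\tau')$, and put $\tau''=a\tau'/n$. Then
$\|A_*-A'\|\le\tau''$. Outside the exceptional set,
$\Phi_{\tau''}(A'-z)-\log|\det(A_*-z)|=O(a)$. Both functions have $L^2$ norm $O(np)$
for the uniform probability measure on the circle. For the second one, this is because
each $\log|z-\lambda_i|$ has norm $O(1+|\log t_j|+\log(2+|c_j|))=O(p)$. By
Cauchy--Schwarz, the mean of $\Phi_{\tau''}(A'-z)$ equals $\ell_j(s)$ up to
$O(\sqrt a\,np)=O(d/p^2)$.

For each $j$ we maintain an open window of values of $s$, initially $(0,\frac12)$. In
each of the first $\nu+1$ calls, we divide every window into $K$ equal parts and apply
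{\sf Lift} to the circles at all the endpoints. We thus learn the mean slopes
$m_1\le\dots\le m_K$ of $\ell_j$ on the parts, with error $O(p^{-2})$.

Let $N$ be the number of eigenvalues on the circles of the window. For $1<i<K$, the
corresponding number for the $i$th open part is at most $m_{i+1}-m_{i-1}$. These
differences sum to at most $2(m_K-m_1)\le2N$. We choose as the new window the part with
the least estimated difference. It contains at most $N/(2p)+O(p^{-2})$ eigenvalues.
Being an integer, this number is at most $N/p$. After $\nu+1$ calls, each window has
length $d$ and contains no eigenvalue.

The last call is applied to the middle circles of the windows. Denote them by $\Gamma_j$,
their radii by $\rho_j\in[t_j,2t_j]$, and the last threshold by $\tau'$.

\begin{lemma}\label{lem:res}
On every $\Gamma_j$ we have $\|(z-A_*)^{-1}\|\le4/\tau'$.
\end{lemma}

\begin{proof}
Normalize the variable so that $\Gamma_j$ is the unit circle. Let $R(z)$ be the
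resolvent and $S$ the maximum of $\|R\|$ on the circle. No eigenvalue lies in
$e^{-d/2}<|z|<e^{d/2}$. For an eigenvalue $\lambda$ inside the circle, the Blaschke
factor $b_\lambda(z)=(z-\lambda)/(1-\bar\lambda z)$ satisfies
\[
 1-|b_\lambda(z)|^2=\frac{(1-|z|^2)(1-|\lambda|^2)}{|1-\bar\lambda z|^2}
 =O\Big(\frac{1-|z|}d\Big)\qquad(|z|\le1).
\]
The product of $R$ with all these factors is holomorphic in the unit disc, so its norm
is at most $S$. Hence $\|R(z)\|\le2S$ for $1-\xi\le|z|\le1$, where $\xi$ is a small
absolute constant times $d/n$. The same argument in the variable $1/z$ gives this bound
for $1\le|z|\le1+\xi$.

By Cauchy's estimate, $\|R'\|\le2S/\xi$ on the circle. So $\|R\|\ge S/2$ on an arc of
length $\xi/2$. This arc has relative measure greater than $a$. It therefore contains a
point where $\|R\|\le1/\tau'$.
\end{proof}

\subsection{Counting the eigenvalues}

Let $n_j$ be the number of eigenvalues of $A_*$ inside $\Gamma_j$. Let $F$ be the circle
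mean of Section~\ref{sec:spread} for the matrix $A_1$. By Lemma~\ref{lem:gain}(i),
\[
 |\Phi_\e(A_*-z)-\Phi_\e(A_1-z)|\le1,\qquad
 r_\e(A_*-z)\le4r_\e(A_1-z)=O(1+n/p^2).
\]
Everywhere $\log|\det(A_*-z)|\le\Phi_\e(A_*-z)$. On $\Gamma_j$,
inequality~\eqref{eq:log} and Lemma~\ref{lem:res} give
\[
 \Phi_\e(A_*-z)-\log|\det(A_*-z)|
 \le\tfrac12r_\e(A_*-z)\big(1+\log(1+16\e^2/\tau'^2)\big)
 =O_\nu\big((1+n/p^2)\log p\big).
\]
The means of $\log|\det(A_*-z)|$ at radii $p\rho_j$ and $\rho_j$ about $c_j$ differ by at
least $n_j\log p$. Consequently
\[
 n_j\le\frac{F(c_j,p\rho_j)-F(c_j,\rho_j)}{\log p}+O_\nu(1+n/p^2)
 \le\beta_{A_1}\big(D(c_j,2pt_j)\big)+O_\nu(1+n/p^2)\le\frac np+C_\nu .
\]

\subsection{The block diagonal form}

Approximate the spectral projectors $\Pi_j$ of $A_*$ for the circles $\Gamma_j$, by
Proposition~\ref{prop:routines}(c). They commute. Put
\[
 Y_j=\prod_{i\le j}(I-\Pi_i),\qquad Y_0=I,\qquad Q_j=Y_{j-1}\Pi_j .
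\]
The discs cover the spectrum. So the $Q_j$ are mutually annihilating spectral projectors
with sum $I$, and $Q_j$ has rank at most $n_j$.

Any product of factors $\Pi_i$ and $I-\Pi_i$ is the spectral projector of a region bounded
by arcs of the circles. By Cauchy's formula and Lemma~\ref{lem:res}, its norm is at most
$1+4\sum_j\rho_j/\tau'$, which is moderate. An error committed in forming $Y_i$ from
$Y_{i-1}$ reaches $Y_j$ multiplied by one such product. So the errors add up with moderate
coefficients, and all the $Q_j$ can be approximated cheaply.

By Proposition~\ref{prop:routines}(d), approximate isometries $X_j$ onto the ranges of the
nonzero $Q_j$. Let $X=(X_1\ X_2\ \cdots)$ and $B_j=X_j^*A_*X_j$. The inverse of $X$ has block
rows $X_j^*Q_j$, so $\|X\|$ and $\|X^{-1}\|$ are moderate. Moreover
\[
 A_*=X\Big(\bigoplus_jB_j\Big)X^{-1},\qquad
 \|A_*-A\|\le\tfrac34\delta,\qquad \|B_j\|\le\|A_*\|<\tfrac32 .
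\]
Replacing $X$ and the $B_j$ by sufficiently good approximations adds at most $\delta/4$ to
the error. Altogether we have made $p^{O(1)}$ calls to cheap routines. \qed

\end{document}
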